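\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{mainthm*}{\normalfont\scshape Main Theorem}
\newtheorem*{conj*}{\normalfont\scshape Profinite Conciseness Conjecture}
\newtheorem*{ques*}{\normalfont\scshape Uniform Width Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\dd{\mathfrak{d}}
\def\bG{\mathbf{G}}
\def\bD{\mathbf{D}}
\def\bC{\mathbf{C}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}

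\title{Verbal width in profinite groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every word has finite width in every profinite group of finite rank, with a bound that depends only on the word and the rank. This answers a question on the uniformity of Jaikin-Zapirain's theorem for compact $p$-adic analytic groups, and it implies that all words are strongly concise in groups of finite rank. By contrast, over every pro-$p$ domain $R$ that is not finite over $\Z_p$ there is a compact $R$-analytic group in which the commutator has infinite width.
\end{abstract}

\section{Introduction}

Let $w$ be a \emph{word} in $k$ variables, that is, an element of the free group of rank $k$. Evaluating $w$ on the $k$-tuples of a group $G$ produces a set $w\{G\}$, and this set generates the \emph{verbal subgroup} $w(G)$. Two classical properties say that $w(G)$ is not much larger than $w\{G\}$. The word is \emph{concise} in a class of groups if, within that class, finiteness of $w\{G\}$ forces finiteness of $w(G)$. It has \emph{width at most $f$} in $G$ if each element of $w(G)$ is a product of at most $f$ elements of $w\{G\}\cup w\{G\}^{-1}$. Finite width is the stronger property. In a profinite group it holds exactly when $w(G)$ is closed \cite{Har}.

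Ivanov \cite{Iva} found a word that is not concise in the class of all groups. For profinite groups the problem is open (see \cite{AS,JZ}):

\begin{conj*}
If a word takes finitely many values in a profinite group, then its verbal subgroup is finite.
\end{conj*}

All words are concise in linear groups \cite{Mer}, and in groups all of whose quotients are residually finite \cite{TS}. Zozaya \cite{Zoz} proved the conjecture for compact groups that are analytic over a pro-$p$ domain $R$. When $R=\Z_p$, conciseness is one step towards a much stronger theorem of Jaikin-Zapirain \cite{JZ}: every word has finite width in every compact $p$-adic analytic group. That theorem concerns one group at a time, and Nikolov's survey \cite{Nik} records the following question (see \cite{Seg} for background).

\begin{ques*}
Given a word $w$ and an integer $r$, is there a number $f(w,r)$ that bounds the width of $w$ in all compact $p$-adic analytic groups of rank $r$?
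\end{ques*}

We answer it positively, and for all profinite groups of finite rank.

\begin{mainthm*}
For every word $w$ and every positive integer $r$ there is a number $f(w,r)$ such that $w$ has width at most $f(w,r)$ in every profinite group of rank at most $r$.
\end{mainthm*}

Equivalently, the width of a word is bounded on the finite groups of a given rank. This is new even for finite $p$-groups. The proof does not use Jaikin-Zapirain's theorem, and it also covers some groups of infinite rank.

\begin{corollary}\label{cor:adelic}
Let $w$ be a word.
\begin{enumerate}
\item[(i)] The width of $w$ in a $d$-generator closed subgroup of $\GL_n(\widehat{\Z})$ is finite and bounded in terms of $w$, $n$ and $d$.
\item[(ii)] The width of $w$ is finite in every profinite group of polynomial subgroup growth.
\end{enumerate}
\end{corollary}

Groups of the form $\prod_p\bG(\Z_p)$, with $\bG$ an algebraic group over $\Q$, were treated by Segal \cite{SegAd}. In (i) the subgroup need not come from an algebraic group.

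Following \cite{DKS}, a word is \emph{strongly concise} in a class of profinite groups if $w(G)$ is finite whenever $|w\{G\}|<2^{\aleph_0}$.

\begin{corollary}\label{cor:concise}
Every word $w$ is strongly concise in the class of profinite groups of finite rank. If $G$ has rank at most $r$ and $w$ takes $m<\infty$ values in $G$, then $|w(G)|\le(2m+1)^{f(w,r)}$.
\end{corollary}

This includes the polyprocyclic groups, which de las Heras and Zozaya \cite{HZ} single out as lying beyond their methods.

One may also ask whether Jaikin-Zapirain's theorem extends to the groups studied in \cite{Zoz}. It extends to no other coefficient ring.

\begin{theorem}\label{thm:R}
Let $R$ be a pro-$p$ domain. Every word has finite width in every compact $R$-analytic group if and only if $R$ is a finitely generated $\Z_p$-module.
\end{theorem}

These results settle the width problem for finite rank and for analytic groups. They do not settle the Profinite Conciseness Conjecture, which remains open.

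The plan of making larger and larger subgroups marginal, by means of a Waring-type lemma and a nilpotent supplement, goes back to Roman'kov's work on polycyclic groups \cite{Rom}. Segal \cite{Seg} developed it for soluble minimax groups. The new point is how to make it uniform. Zozaya studies one group over a large Noetherian ring through its specialisations. We go the other way: we assemble infinitely many finite groups into one group acting on a Noetherian module. For this we adapt Swan's construction of representations of polycyclic groups \cite{Swan}.

\medskip
\noindent\textit{Notation and conventions.} The \emph{rank} of a profinite group is the least $r$ such that all closed subgroups can be topologically generated by $r$ elements. We write $X^{(k)}$ for a Cartesian power, $B^m$ for the group of $m$th powers of an abelian group $B$, and $I(N)$ for the augmentation ideal of $\Z[N]$. We put $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. A finite group is \emph{semisimple} if it is a direct product, possibly empty, of non-abelian simple groups. A \emph{pro-$p$ domain} is a complete Noetherian local domain, not a field, with finite residue field of characteristic $p$. The trivial word has width $0$, so from now on $w$ is a non-trivial word in $k$ variables.

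\section{Word maps along cyclic subgroups}

This section describes the mechanism by which we find whole subgroups of short elements.

\subsection{Marginal subgroups and formulae}

The \emph{length} of $g\in w(G)$ is the least number of factors from $w\{G\}\cup w\{G\}^{-1}$ whose product is $g$. Conjugation and inversion preserve length, and homomorphisms do not increase it. Every element of $w(G/N)$ has a preimage of the same length. This gives the following.

\begin{lemma}\label{lem:ext}
Let $N\le w(G)$ be normal in $G$. If the elements of $N$ have length at most $a$, and $w$ has width at most $b$ in $G/N$, then $w$ has width at most $a+b$ in $G$.
\end{lemma}

Products and powers of tuples are taken entry by entry. For $x,u\in G^{(k)}$ put
\[
\delta(x,u)=w(x)^{-1}w(xu),
\]
an element of length at most $2$. For a normal subgroup $N$ of $G$ let
\[
w(G;N)=\big\langle\delta(x,u)\mid x\in G^{(k)},\ u\in N^{(k)}\big\rangle .
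\]
This is a normal subgroup of $G$ contained in $w(G)$. We call $N$ \emph{marginal} if $w(G;N)=1$. The image of $N$ in $G/w(G;N)$ is marginal.

Define elements $\tau_j=\tau_j(x,u)$ of $w(G)$ recursively by
\begin{equation}\label{eq:HP}
\delta(x,u^n)=\tau_1^{\binom n1}\tau_2^{\binom n2}\cdots\tau_n^{\binom nn}\qquad(n\ge1).
\end{equation}
They depend only on the sequence $\delta(x,u^n)$, and they are compatible with homomorphisms.

\begin{lemma}\label{lem:HP}
Suppose that the entries of $u$ lie in a nilpotent subgroup $C$ of class $c$ which is normalised by the entries of $x$. Then $\tau_j(x,u)=1$ for all $j>c$.
\end{lemma}
\begin{proof}
In the product $w(xu^n)$, move the entries of $x$ to the left. This gives $\delta(x,u^n)=a_1^n\cdots a_s^n$, where each $a_l\in C$ is a conjugate of an entry of $u$ or of its inverse, and does not depend on $n$. By the Hall--Petresco formula \cite[Satz III.9.4]{Hup}, $\tau_j\in\gamma_j(C)$.
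\end{proof}

\subsection{Tame pairs}

\begin{definition}
The pair $(x,u)$ is \emph{tame} if there are positive integers $c$ and $e$ such that $\tau_j(x,u)^e=1$ for all $j>c$.
\end{definition}

\begin{lemma}\label{lem:waring}
Suppose that $w(G)$ is abelian and that $(x,u)$ is tame. Then there is $m\ge1$ such that the powers of $\delta(x,u)^m$ have bounded length.
\end{lemma}
\begin{proof}
Write $w(G)$ additively and put $F(n)=c!\,e\,\delta(x,u^n)$ for $n\ge0$. These elements have bounded length. By \eqref{eq:HP} there are $b_1,\dots,b_c\in w(G)$ with
\[
F(n)=nb_1+n^2b_2+\dots+n^cb_c\qquad(n\ge0).
\]
Let $v>0$ be the determinant of the matrix $(s^j)_{1\le s,j\le c}$. By Cramer's rule, $vn^jb_j$ is a combination of $F(n),F(2n),\dots,F(cn)$ with integer coefficients independent of $n$. So its length is bounded independently of $n$.

The $(j-1)$th forward difference of the polynomial $n^j$ is $j!\,n$ plus a constant. Hence the elements $v\,j!\,nb_j$ have bounded length, and so do the elements $v\,c!\,nb_j$. Summing over $j$, we see that the multiples of $v\,c!\,F(1)$ have bounded length.
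\end{proof}

\section{Change of rings}

We now pass from many abelian groups of bounded rank to one module over a Noetherian ring.

\begin{lemma}\label{lem:ring}
Let $\Gamma$ be a finitely generated group. Let $V_i$ $(i\in I)$ be $\Gamma$-modules, each generated as an abelian group by $n$ elements. Then there are a finitely generated subring $\Lambda$ of $\prod_i\Z$ and a finitely generated $\Gamma$-invariant $\Lambda$-submodule $M$ of $\prod_iV_i$ that projects onto each $V_i$.
\end{lemma}
\begin{proof}
Choose generators $v_{i1},\dots,v_{in}$ of $V_i$, and put $v_j=(v_{ij})_i$. Let $g$ run through a finite symmetric generating set of $\Gamma$. There are $\lambda_{gjl}\in\prod_i\Z$ with $gv_j=\sum_l\lambda_{gjl}v_l$. Let $\Lambda$ be the ring generated by the $\lambda_{gjl}$, and let $M=\sum_j\Lambda v_j$.
\end{proof}

Note that $\Gamma$ acts $\Lambda$-linearly, and that an element of $\Z[\Gamma]$ annihilates $M$ if and only if it annihilates every $V_i$. Note also that $\Lambda$ acts on each $V_i$ by integers.

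\begin{definition}
An \emph{$r$-family} consists of a finitely generated group $\Gamma$ that satisfies a non-trivial law, and epimorphisms $\pi_i\colon\Gamma\to G_i$ $(i\in I)$ whose kernels intersect trivially. Each $G_i$ is required to be a finite group of rank at most $r$ with a soluble normal subgroup of index at most $r$.
\end{definition}

If $K$ is normal in $\Gamma$, then the groups $G_i/\pi_i(K)$, together with the image of $\Gamma$ in their product, form another $r$-family. We call it the \emph{quotient by $K$}. For the rest of this section we fix an $r$-family.

\begin{proposition}\label{prop:structure}
There are normal subgroups $\Delta\le\Gamma_0$ of $\Gamma$ such that $\Delta$ is nilpotent, $\Gamma_0/\Delta$ is free abelian of finite rank, and $\Gamma/\Gamma_0$ is finite.
\end{proposition}
\begin{proof}
Consider all abelian sections $A/B$ of all the $G_i$, with $A$ and $B$ normal in $G_i$. They are $\Gamma$-modules under conjugation, and each is generated by $r$ elements. Let $\Lambda$ and $M$ be given by Lemma \ref{lem:ring} for this collection.

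If $M\ne0$, let $\p$ be maximal among the annihilators of non-zero elements of $M$. Then $\p$ is prime, and the elements killed by $\p$ form a non-zero $\Gamma$-invariant submodule that is torsion-free over $\Lambda/\p$. Since $M$ is Noetherian, repeating this step gives a finite $\Gamma$-invariant filtration of $M$. Each factor embeds, compatibly with $\Gamma$, in a finite-dimensional vector space over a field.

On each of these spaces $\Gamma$ acts as a finitely generated linear group satisfying a law. Such a group is virtually soluble by Tits' alternative \cite{Tits}. It is therefore virtually triangularisable over the algebraic closure \cite[Theorem 3.6]{Weh}. So there are a normal subgroup $\Gamma_1$ of finite index in $\Gamma$ and an integer $c$ such that $\Delta=\Gamma_1'$ satisfies $I(\Delta)^cM=0$. We may assume that $\Gamma_1$ lies in every subgroup of index at most $r$. Then each $D=\pi_i(\Delta)$ is soluble.

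The group $D$ acts nilpotently on the factors of its derived series, so it is nilpotent. The section $\gamma_{c+1}(D)/\gamma_{2c+2}(D)$ is abelian, and hence it is annihilated by $I(\Delta)^c$. This means that $\gamma_{2c+1}(D)=\gamma_{2c+2}(D)$, so $D$ has class at most $2c$. As this holds for all $i$, the group $\Delta$ is nilpotent. Finally, let $\Gamma_0/\Delta$ be a torsion-free power subgroup of the finitely generated abelian group $\Gamma_1/\Delta$.
\end{proof}

Conjugation does not detect central elements, so we need larger modules. The inductive step below is Swan's \cite{Swan}, with a count of generators added.

\begin{lemma}\label{lem:swan}
There are positive integers $n,c,e$ and $\Gamma$-modules $V_i$ $(i\in I)$ such that, for every $i$,
\begin{enumerate}
\item[(i)] $V_i$ is generated by $n$ elements as an abelian group;
\item[(ii)] $I(\Delta)^cV_i=0$;
\item[(iii)] if $g\in\Delta$ acts trivially on $V_i$, then $\pi_i(g)^e=1$.
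\end{enumerate}
\end{lemma}
\begin{proof}
In this proof ``bounded'' means bounded independently of $i$. Choose $c$ with $\gamma_c(\Delta)=1$. Fix $i$ and work in the group $\Gamma/(\Delta\cap\ker\pi_i)$. Let $N_0$ be the image of $\Delta$. It is isomorphic to $\pi_i(\Delta)$, so it is generated by $r$ elements. Lift a basis of $\Gamma_0/\Delta$ to elements $t_1,\dots,t_s$, and put $N_j=N_{j-1}\rtimes\langle t_j\rangle$. Thus $N_s$ is the image of $\Gamma_0$. Write $\dd=I(N_0)$.

By induction on $j$ we construct an $N_j$-module $V$ that satisfies (i)--(iii), with $n$ bounded. For $j=0$ take $V=\Z[N_0]/\dd^c$, which is additively generated by $1+r+\dots+r^{c-1}$ elements. The kernel of the action is the $c$th dimension subgroup of $N_0$. By Sjogren's theorem \cite{Sjo}, the $c$th dimension subgroup of any group has, modulo $\gamma_c$, exponent dividing a number $e$ that depends only on $c$. This gives (iii).

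Suppose that $V$ has been constructed for $N_{j-1}$. Put $A=\Z[N_{j-1}]$, let $J$ be the annihilator of $V$ in $A$, and let $L=J+\dd A$. The element $t_j$ acts trivially on $A/\dd A$ by conjugation, so it normalises the ideal $L$. Moreover $L^c\subseteq J$, by (ii). Let
\[
V'=A/L^c ,
\]
with $N_{j-1}$ acting by left multiplication and $t_j$ by conjugation. This is an $N_j$-module satisfying (ii). An element of $N_0$ that acts trivially on $V'$ lies in $1+J$, so (iii) holds as well.

It remains to check (i). Since $A/J$ embeds in $\End(V)$, the group $A/L$ is additively generated by the images of boundedly many elements $b_l\in A$. Let $B$ be their additive span. Let $g$ run through a symmetric generating set of $N_{j-1}$ of bounded size. From each of the elements $1$ and $b_lg$ subtract an element of $B$ that is congruent to it modulo $L$. Let $L_0\subseteq L$ be the right ideal generated by these differences and by $B\cap L$. It has a bounded number $m$ of generators.

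The group $B+L_0$ contains $1$ and is stable under right multiplication by each $g$, so it equals $A$. Therefore $L=(B\cap L)+L_0=L_0$. It follows that $L^h$ is generated as a right ideal by $m^h$ elements, so $L^h/L^{h+1}$ is a quotient of a direct sum of $m^h$ copies of $A/L$. Hence $V'$ has boundedly many additive generators.

This produces a $\Gamma_0$-module. Let $V_i$ be the $\Gamma$-module induced from it. As $\Delta$ is normal and $|\Gamma:\Gamma_0|$ is finite, (i)--(iii) persist.
\end{proof}

The next proposition contains all that we shall use from this section, apart from Proposition \ref{prop:structure}. The linearity argument in (i) is the usual one for automorphisms of Noetherian modules (cf.\ \cite{Weh2}).

\begin{proposition}\label{prop:linear}
\begin{enumerate}
\item[(i)] There is a normal subgroup $T$ of $\Gamma$, of finite exponent, such that $\Gamma/T$ is linear over $\C$.
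\item[(ii)] Every abelian subgroup $B$ of $\Gamma$ has a finitely generated subgroup $B_0$ such that, for some $m\ge1$, we have $\pi_i(B)^m\le\pi_i(B_0)$ for all $i\in I$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V_i$, $c$ and $e$ be as in Lemma \ref{lem:swan}. Let $\Lambda$ and $M$ be given by Lemma \ref{lem:ring} for these modules.

(i) Put $W=M\otimes\Q$, a finitely generated module over the Noetherian ring $S=\Lambda\otimes\Q$. By primary decomposition, for large $h$ the $\Gamma$-equivariant map
\[
W\longrightarrow\bigoplus_{\p}W_\p/\p^hW_\p
\]
is injective, where $\p$ runs through the finitely many associated primes of $W$. By Cohen's structure theorem, the Artinian local $\Q$-algebra $S_\p/\p^hS_\p$ contains a copy of its residue field. So each summand is a finite-dimensional representation of $\Gamma$ over a finitely generated field of characteristic $0$. Embed these fields in $\C$, and add a faithful complex representation of the finitely generated virtually abelian group $\Gamma/\Delta$. The kernel $T$ of the resulting representation lies in $\Delta$ and acts trivially on $W$.

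The additive torsion subgroup of $M$ is a finitely generated $\Lambda$-module, so it is killed by some integer $q\ge1$. If $g\in T$, then both $q(g-1)$ and $(g-1)^c$ annihilate $M$. Since $q$ divides $\binom{q\,c!}{j}$ for $1\le j<c$, the element $g^{q\,c!}$ acts trivially on $M$. By Lemma \ref{lem:swan}(iii), $g^{q\,c!\,e}$ lies in every $\ker\pi_i$, so it is trivial.

(ii) The group $B/(B\cap\Delta)$ is finitely generated, so we may assume that $B\le\Delta$. For $b\in B$ consider the truncated logarithm
\[
\ell(b)=\sum_{j=1}^{c-1}(-1)^{j-1}\frac{c!}{j}\,(b-1)^j\in\Z[B].
\]
Modulo $I(B)^c$ we have
\[
\ell(bb')=\ell(b)+\ell(b'),\qquad b^{(c!)^2}=1+\sum_{j=1}^{c-1}\frac{(c!)^j}{j!}\,\ell(b)^j .
\]
Indeed, these identities have integer coefficients. They hold in $\Q[X,Y]/(X,Y)^c$, and hence in its subring $\Z[X,Y]/(X,Y)^c$.

The $\Lambda$-module $\End_\Lambda(M)$ is Noetherian. So the submodule spanned by the operators $\ell(b)$ is spanned by finitely many of them, say $\ell(b_1),\dots,\ell(b_s)$. Let $B_0=\langle b_1,\dots,b_s\rangle$.

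Take $b\in B$ and $i\in I$. Since $\Lambda$ acts on $V_i$ by integers, $\ell(b)=\sum_jn_j\ell(b_j)$ on $V_i$ for some $n_j\in\Z$. Put $b'=b\prod_jb_j^{-n_j}$. Then $\ell(b')$ annihilates $V_i$, so $(b')^{(c!)^2}$ acts trivially on $V_i$. Hence $\pi_i(b')^m=1$ with $m=(c!)^2e$, and $\pi_i(b)^m\in\pi_i(B_0)$.
\end{proof}

\section{Proof of the Main Theorem}

We first treat the groups in which the verbal subgroup is abelian. The general case is then reduced to this one.

\subsection{Abelian verbal subgroups}

\begin{lemma}\label{lem:step}
Consider an $r$-family in which $w(\Gamma)$ is abelian. Let $N$ be a normal subgroup of $\Gamma$ such that all pairs $(x,u)$ with $x\in\Gamma^{(k)}$ and $u\in N^{(k)}$ are tame. Then the elements of $\pi_i(w(\Gamma;N))$ have length bounded independently of $i$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:linear}(ii) to $B=w(\Gamma;N)$. We may enlarge $B_0$ so that it is generated by finitely many elements $\delta_j=\delta(x_j,u_j)$ with $u_j\in N^{(k)}$. By Lemma \ref{lem:waring} there is $m'\ge1$ such that the powers of each $\delta_j^{m'}$ have bounded length. As $B$ is abelian, the elements of $B_0^{m'}$ have length at most some number $a$.

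The quotient $\pi_i(B)/\pi_i(B_0^{m'})$ is abelian, of rank at most $r$ and of exponent dividing $mm'$. So its order is at most $(mm')^r$. It is generated by images of elements of length at most $2$. Thus the elements of $\pi_i(B)$ have length at most $a+2(mm')^r$.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $G$ be a finite group of rank at most $r$ with a soluble normal subgroup of index at most $r$. If $w(G)$ is abelian, then the width of $w$ in $G$ is bounded in terms of $w$ and $r$.
\end{proposition}
\begin{proof}
Let $G_i$ $(i\in I)$ represent all isomorphism types of such groups, and choose $r$ generators in each. These define $r$ elements of $\prod_iG_i$. Let $\Gamma$ be the subgroup they generate. Then $w(\Gamma)$ is abelian, so $\Gamma$ satisfies the non-trivial law $[w(x),w(y)]$. We have an $r$-family, and we must bound the width of $w$ in $G_i$ independently of $i$.

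By Lemmas \ref{lem:ext} and \ref{lem:step}, whenever $N$ is as in Lemma \ref{lem:step} we may replace the family by its quotient by $w(\Gamma;N)$. In the new family the image of $N$ is marginal. We shall do this twice.

\smallskip
\emph{Step 1.} By Lemma \ref{lem:HP}, we can take for $N$ the nilpotent subgroup $\Delta$ of Proposition \ref{prop:structure}. So we may assume that $\Gamma$ has a marginal normal subgroup $D$ with $\Gamma/D$ virtually abelian.

\smallskip
\emph{Step 2.} Apply Proposition \ref{prop:linear}(i) to the present family, and regard $\Gamma/T$ as a subgroup of some $\GL_n(\C)$. Let $\bG$ and $\bD$ be the Zariski closures of the images of $\Gamma$ and $D$. The identity $w(xu)=w(x)$ extends to $\bG^{(k)}\times\bD^{(k)}$, so the normal subgroup $\bD$ is marginal in $\bG$. Since $\Gamma/D$ is virtually abelian, the identity component $\bG^\circ$ is abelian modulo $\bG^\circ\cap\bD$.

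Let $\bC$ be a Cartan subgroup of $\bG^\circ$. Cartan subgroups are nilpotent and conjugate, and surjective morphisms of connected groups carry them onto Cartan subgroups \c\relax{}\cite[11.14 and 12.1]{Bor}. Hence $\bG^\circ\le\bD\bC$, and the Frattini argument gives
\[
\bG=\bG^\circ N_\bG(\bC)=\bD\,N_\bG(\bC).
\]
Let $N$ be the preimage of $\bG^\circ$ in $\Gamma$, a normal subgroup of finite index. Take $x\in\Gamma^{(k)}$ and $u\in N^{(k)}$. Their images in $\bG$ are congruent modulo $\bD$ to tuples $x'\in N_\bG(\bC)^{(k)}$ and $u'\in\bC^{(k)}$. As $\bD$ is marginal, the image of $\delta(x,u^n)$ is $\delta(x',u'^n)$ for every $n$. By Lemma \ref{lem:HP}, $\tau_j(x,u)\in T$ whenever $j$ exceeds the class of $\bC$. Since $T$ has finite exponent, the pair $(x,u)$ is tame.

So we may assume that $\Gamma$ has a marginal subgroup of finite index.

\smallskip
\emph{Step 3.} Now $w\{\Gamma\}$ is finite. Take a new $T$ from Proposition \ref{prop:linear}(i). Every word is concise in linear groups \cite{Mer}, so $w(\Gamma/T)$ is finite. Therefore $w(\Gamma)$ has finite exponent, say $e$. Each $w(G_i)$ is abelian of rank at most $r$, so it has order at most $e^r$. In particular, the width of $w$ in $G_i$ is at most $e^r$.
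\end{proof}

\subsection{General case}

Call a finite group $Q$ \emph{central-by-semisimple} if $Q/Z(Q)$ is semisimple. This property passes to normal subgroups, quotients and subdirect products. We prove the following statement, which is wider than the Main Theorem.

\begin{theorem}\label{thm:general}
Let $G$ be an $r$-generator finite group with normal subgroups $S\le G_1$. Suppose that $S$ is soluble of rank at most $r$, that $G_1/S$ is central-by-semisimple, and that $|G:G_1|\le r$. Then the width of $w$ in $G$ is bounded in terms of $w$ and $r$.
\end{theorem}

We use two published results, both of which depend on the classification of finite simple groups.
\begin{enumerate}
\item[(A)] (Shalev \cite{Sha}.) There is $n(w)$ such that, in a non-abelian finite simple group of order at least $n(w)$, every element is a product of three values of $w$.
\item[(B)] (Nikolov and Segal \cite[Theorems 1.2 and 1.6]{NS}.) If a finite group $H$ has a symmetric generating set $Y$, then every element of $H'$ is a product of commutators $[h,y]$, with $h\in H$ and $y\in Y$, whose number is bounded in terms of $|Y|$.
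\end{enumerate}
If $y$ has length $a$, then $[h,y]=(y^{-1})^hy$ has length at most $2a$. So, in order to apply (B), we need to generate $w(G)$ by boundedly many elements of bounded length.

\begin{lemma}\label{lem:gen}
Let $N$ be a nilpotent normal subgroup, of rank at most $r$, of a finite group $H$. Suppose that $H=N\langle Y\rangle=H'\langle Y\rangle$. Then $H$ is generated by $Y$ together with $r$ elements of the form $\prod_{y\in Y}[n_y,y]$, where $n_y\in N$.
\end{lemma}
\begin{proof}
Since $N'\le\Phi(N)\le\Phi(H)$, we may assume that $N$ is abelian. The elements of the given form then make up a subgroup $A$ of $N$. It is normal in $H$, and $N/A$ is central in $H/A$. From $H=N\langle Y\rangle$ we get $H'\le A\langle Y\rangle$, and so $H=A\langle Y\rangle$. Finally, $A$ is generated by $r$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Here ``bounded'' means bounded in terms of $w$ and $r$. Put $H=w(G)$.

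Let $Z/S$ be the centre of $G_1/S$, and let $G_2/Z$ be the product of those simple factors of $G_1/Z$ that have order at least $n(w)$. The group $G_1$ has boundedly many generators, so it has boundedly many normal subgroups of index less than $n(w)$. Hence $G_2$ is a normal subgroup of bounded index in $G$, and it too has boundedly many generators. Define $E$ by $E/S=(G_2/S)'$. Then $G_2=ZE$, the group $E/S$ is perfect, and $G_2/E$ is abelian of bounded rank.

The group $E/(E\cap Z)\cong G_2/Z$ has a generating set of bounded size. By (A), applied in each simple factor, these generators lift to a set $Y_0\subseteq H\cap E$ of elements of length at most $3$. A perfect group has no proper supplement to a central subgroup, so
\begin{equation}\label{eq:E}
E=\langle Y_0\rangle S .
\end{equation}
As $E/S$ is perfect, it follows that $E\le H'S$. Therefore $G/H'$ has bounded rank, and the image of $G_2$ in it is soluble. By Proposition \ref{prop:abelian}, $w$ has bounded width in $G/H'$. In view of Lemma \ref{lem:ext} and (B), it now suffices to find a bounded number of elements of bounded length that generate $H$.

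The quotient of $S$ by its Fitting subgroup embeds in a product of soluble subgroups of groups $\GL_r(\F_p)$, through its action on the chief factors of $S$. So it has bounded derived length, by Zassenhaus' theorem \cite[Theorem 3.7]{Weh}. Thus $S$ has a characteristic series $S=S_0\ge S_1\ge\dots\ge S_h=1$ of bounded length with nilpotent factors. Consider the series
\[
H\ \ge\ H\cap G_2\ \ge\ H\cap E\ \ge\ H\cap S_0\ \ge\ \dots\ \ge\ H\cap S_h=1 .
\]

The group $H/H'$ has bounded rank, and all its elements have bounded length. The group $H/(H\cap G_2)$ has bounded order and is generated by values of $w$. So there is a bounded set $Y$ of elements of bounded length with
\[
H=H'\langle Y\rangle=(H\cap G_2)\langle Y\rangle .
\]
We enlarge $Y$ successively, so that it generates $H$ modulo each later term of the series. For the factor $(H\cap E)/(H\cap S)$ we add $Y_0$, which suffices by \eqref{eq:E}. Each of the remaining factors is nilpotent of bounded rank, and there we apply Lemma \ref{lem:gen} to the corresponding quotient of $H$. At each step the size of $Y$ and the lengths of its elements remain bounded, and the number of steps is bounded. At the end $Y$ generates $H$.
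\end{proof}

Suppose that $w$ has width at most $f$ in every finite continuous quotient of a profinite group $G$. The products of at most $f$ elements of $w\{G\}\cup w\{G\}^{-1}$ form a compact set, and this set is dense in the closure of $w(G)$. So $w$ has width at most $f$ in $G$, and $w(G)$ is closed. It is therefore enough to consider finite quotients below.

\begin{proof}[Proof of the Main Theorem]
Let $G$ be a finite group of rank at most $r$, with soluble radical $S$. Let $G_1/S=T_1\times\dots\times T_m$ be the socle of $G/S$, where the $T_j$ are non-abelian simple groups. Each $T_j$ has even order, so $m\le r$.

By the classification, $|\Out(T_j)|$ is bounded in terms of $r$. Indeed, for a group of Lie type this order is bounded in terms of the Lie rank and the degree of the field over its prime field, and both are bounded in terms of the rank of a Sylow subgroup in the defining characteristic. Hence $|G:G_1|\le m!\prod_j|\Out(T_j)|$ is bounded in terms of $r$, and Theorem \ref{thm:general} applies with a larger value of $r$.
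\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adelic}]
(i) Let $G$ be a $d$-generator subgroup of $\GL_n(\Z/m\Z)$. For each prime $p$ dividing $m$, let $Q_p$ be the image of $G$ in $\GL_n(\F_p)$, taken modulo its largest normal $p$-subgroup. Let $S$ be the kernel of $G\to\prod_pQ_p$. It is a subgroup of a product of $p$-subgroups of groups $\GL_n(\Z/p^a\Z)$, one for each $p$. So $S$ is nilpotent, of rank bounded in terms of $n$ (cf.\ \cite[Chapter 5]{DDMS}).

The group $Q_p$ acts faithfully on the sum of the composition factors of $\F_p^{(n)}$, and it has no non-trivial normal $p$-subgroup. By the theorem of Larsen and Pink \cite[Theorem 0.2]{LP}, it has normal subgroups $A\le Q$ such that $A$ is an abelian $p'$-group, $Q/A$ is semisimple, and $|Q_p:Q|\le J(n)$, where $J(n)$ depends only on $n$. The group $Q_p$ permutes the at most $n$ eigencharacters of $A$. So $C_Q(A)$ is a central-by-semisimple normal subgroup of $Q_p$ of index at most $n!\,J(n)$.

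Let $G_1$ be the intersection of the normal subgroups of $G$ that contain $S$ and have index at most $n!\,J(n)$. Its index is bounded in terms of $n$ and $d$. The group $G_1/S$ is a subdirect product of normal subgroups of the groups $C_Q(A)$, so it is central-by-semisimple. Now apply Theorem \ref{thm:general}.

(ii) By the structure theorem of Segal and Shalev \cite{SS} (see also \cite[Chapter 10]{LS}), a profinite group $G$ of polynomial subgroup growth is finitely generated and has closed normal subgroups $S\le G_1$ with the following properties: $S$ is prosoluble of finite rank, $G/G_1$ is finite, and $G_1/S$ is a central extension of a Cartesian product of non-abelian finite simple groups. So all finite continuous quotients of $G$ satisfy the hypothesis of Theorem \ref{thm:general} for one value of $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:concise}]
The bound on $|w(G)|$ is immediate from the Main Theorem. If $|w\{G\}|<2^{\aleph_0}$, then $w(G)$ is a closed subgroup of cardinality less than $2^{\aleph_0}$. An infinite profinite group has at least $2^{\aleph_0}$ elements, so $w(G)$ is finite.
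\end{proof}

\begin{remark*}
The proof gives no explicit value of $f(w,r)$, because the Noetherian arguments of Section 3 are applied to a single infinite family. The classification of finite simple groups is not used in Proposition \ref{prop:abelian}.
\end{remark*}

\section{\texorpdfstring{$R$}{R}-analytic groups}

Let $R$ be a pro-$p$ domain with maximal ideal $\m$. A $d$-dimensional formal group law over $R$ makes $\m^{(d)}$ into a compact $R$-analytic group \cite[Chapter 13]{DDMS}.

\begin{proof}[Proof of Theorem \ref{thm:R}]
If $R$ is a finitely generated $\Z_p$-module, then a compact $R$-analytic group is $p$-adic analytic by restriction of scalars, so it has finite rank \cite[Chapters 8 and 13]{DDMS}. The conclusion is then Jaikin-Zapirain's theorem, a case of the Main Theorem.

Suppose that $R$ is not finitely generated over $\Z_p$. Then $R/pR$ is infinite, so there is a prime ideal $\p$ containing $p$ such that $R/\p$ has Krull dimension one. The field of fractions $K$ of $R/\p$ is a local field of characteristic $p$, and $R/\p$ is open in its valuation ring $\mathcal O$. Let $\n$ be the image of $\m$ in $K$, an open subgroup of $\mathcal O$. Choose $t\in\m$ whose image in $K$, also written $t$, is not a $p$th power.

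\smallskip
\emph{The group.} Put $i_m=m^2+m$ and $j_m=m^2$ for $m\ge1$, so that $j_1<i_1<j_2<i_2<\cdots$. Consider the power series
\[
\varphi(X)=\sum_{m\ge1}t^{p^{i_m-1}}X^{p^{i_m}},\qquad
\psi(X)=\sum_{m\ge1}t^{p^{j_m-1}}X^{p^{j_m}} .
\]
For each $i$, the polynomial $\big((X+Y)^{p^i}-X^{p^i}-Y^{p^i}\big)/p$ has integer coefficients and is a symmetric $2$-cocycle. Summing these, we obtain a symmetric $2$-cocycle $C\in R[[X,Y]]$ with $\varphi(X+Y)=\varphi(X)+\varphi(Y)+pC(X,Y)$. The rule
\[
(x,x')+(u,u')=\big(x+u,\ x'+u'-C(x,u)\big)
\]
makes $\m^{(2)}$ into an abelian group $A$, and $\Phi(x,x')=\varphi(x)+px'$ is a homomorphism $A\to\m$. In the same way $\psi$ gives an abelian group $B$ and a homomorphism $\Psi\colon B\to\m$. Let $G=A\times B\times\m$, with product
\[
(a,b,z)(a',b',z')=\big(a+a',\ b+b',\ z+z'+\Phi(a)\Psi(b')\big).
\]
This is a compact $R$-analytic group of dimension $5$. The commutators in $G$ are the elements $\Phi(a)\Psi(b')-\Phi(a')\Psi(b)$ of the last factor.

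Assume that the commutator has width at most $\ell$ in $G$. Reduce modulo $\p$, and let $U$ be the additive subgroup of $K$ generated by the products $\varphi(x)\psi(y)$ with $x,y\in\n$. Then every element of $U$ is a sum of $2\ell$ such products. We shall derive a contradiction.

\smallskip
\emph{Coordinates on $K$.} Let $n\ge1$. Every $z\in K$ can be written uniquely as $\sum_{0\le a<p^n}t^az_a^{p^n}$ with $z_a\in K$. Put $\theta_n(z)=z_{p^{n-1}}$. The map $\theta_n$ is additive and continuous. It sends $t^{p^{n-1}}z^{p^n}$ to $z$, and it vanishes on
\[
W_h=\{t^{p^{h-1}}z^{p^h}\mid z\in K\}
\]
for every $h\ge1$ with $h\ne n$.

The product of the term of index $i_l$ in $\varphi(x)$ with the term of index $j_m$ in $\psi(y)$ lies in $W_h$, where $h=\min(i_l,j_m)$. It follows that
\[
\theta_{j_m}\big(\varphi(x)\psi(y)\big)=y\,\varphi_m(x),\qquad\text{where}\quad
\varphi_m(X)=\sum_{l\ge m}t^{p^{i_l-j_m-1}}X^{p^{i_l-j_m}} .
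\]
The lowest term of $\varphi_m$ has degree $p^m$. Hence $\varphi_1,\varphi_2,\dots$ are linearly independent over $K$ as functions on $\n$.

\smallskip
\emph{Counting.} Fix $s>4\ell$ and put $v(x)=(\varphi_1(x),\dots,\varphi_s(x))$. The image $U_s$ of $U$ under $(\theta_{j_1},\dots,\theta_{j_s})$ is generated by the vectors $y\,v(x)$ with $x,y\in\n$. The vectors $v(x)$ span $K^{(s)}$, so $U_s$ is an open subgroup of $\mathcal O^{(s)}$, of some finite index $c$.

Let $\varpi$ be a uniformiser of $\mathcal O$, and let $q=|\mathcal O/\varpi\mathcal O|$. For every $N$, the image of $U_s$ modulo $\varpi^N$ has at least $q^{sN}/c$ elements. On the other hand, each element of $U_s$ is a sum of $2\ell$ vectors $y\,v(x)$. Its class modulo $\varpi^N$ depends only on the classes of the $4\ell$ elements $x$ and $y$ involved. So $q^{sN}/c\le q^{4\ell N}$ for all $N$, which is impossible.

Thus the commutator has infinite width in $G$.
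\end{proof}

\end{document}
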